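\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\La}{\Lambda}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bq}{\mathbf q}
\newcommand{\Rv}{R^{\mathrm{vir}}}
\newcommand{\RM}{R^{\mathrm{May}}}
\newcommand{\rM}{\rho^{\mathrm{May}}}

\begin{document}

\title[Density expansions beyond the activity expansion]{Convergence of density expansions of correlation functions beyond the activity expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a non-negative pair potential the density expansions of the correlation functions and the virial series converge absolutely for $\rho\,C(\beta)\le 1/2$. The best general constant proved so far was Groeneveld's $0.23196$. As a consequence, the virial series converges on a strictly larger range of densities than the one reached by the activity expansion. The criterion extends to all stable potentials, with the stability constant multiplying only the attractive part. In the interior of the domain we obtain the Ornstein-Zernike equation and the thermodynamic limit in the canonical ensemble. On general state spaces the constant $1/2$ cannot be replaced by $0.63$.
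\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The classical theory of fluids rests on expansions of the correlation functions in powers of the density $\rho$, with coefficients given by sums over graphs without articulation vertices \cite{MMo,MH,S}. Kuna and Tsagkarogiannis \cite{KT} proved that these expansions, and the one of the direct correlation function, converge when $\rho\,C(\beta)<c_0$. Here $C(\beta)$ is the integral of the modulus of Mayer's function, and $c_0$ is the small constant of the canonical cluster expansion of \cite{PT}.

The density is, however, expected to be a better variable than the activity. It has been conjectured that, at least for repulsive interactions, the virial series converges in a larger domain than the activity series. We refer to the introduction of \cite{J21}, where the conjecture is traced to Groeneveld and to Brydges.

In this paper we estimate the density expansions without passing through a convergent activity expansion. The main results are the following:
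\begin{enumerate}
\item\label{i1} For non-negative potentials, the expansions of the correlation functions and the virial series converge absolutely for $\rho\,C(\beta)\le1/2$, also for inhomogeneous systems. For stable potentials it suffices that $\rho\,(2C_++8e^{\beta\bar B}C_-)\le1$, where $C_+$ and $C_-$ measure repulsion and attraction and $\bar B$ is Basuev's stability constant.
\item\label{i2} In the interior of this domain the direct correlation function is bounded and integrable, and it solves the Ornstein-Zernike equation. The series are the limits of the canonical correlation functions.
\item\label{i3} For every non-negative potential on $\R^d$, the densities reached by positive activities in the disc of convergence of the Mayer series have supremum strictly below $1/(2C(\beta))$. This proves the conjecture when the two domains are compared on the density axis, as in \cite{J12}.
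\item\label{i4} On general state spaces, the constants $2$ and $8$ in (\ref{i1}) cannot be lowered below $1.58$ and $4$. Moreover, the virial radius can be smaller than the radius of the activity disc itself.
\end{enumerate}

Let us recall what was known for non-negative potentials, in units of $1/C(\beta)$. Lebowitz and Penrose \cite{LP} obtained the radius $0.1447$ by inverting the activity series. Groeneveld \cite{G67} reached $0.23196$ and announced $0.27846$ without proof. His bound was recovered from tree expansions by Ramawadh and Tate \cite{RT} and by Nguyen and Fern\'andez \cite{NF}. The latter also gave a potential-dependent refinement, which equals $0.3002$ for hard discs and never exceeds $1/2$. Jansen \cite{J21} proved these bounds for all correlation functions. For inhomogeneous systems Jansen, Kuna and Tsagkarogiannis \cite{JKT} obtained $1/(2e)$, and in the canonical ensemble Scola \cite{Sc} recently obtained $0.1794$. For stable potentials see \cite{PY,P17,P20} and Remark~\ref{compare}. Analyticity near the positive activity axis is known in a larger range \cite{MP,GJ}, but it does not give convergence of power series at the origin.

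Our starting point is the idea of Michelen and Perkins \cite{MP}, going back to Weitz \cite{W}, of switching on the repulsion of one particle gradually. We apply it to the logarithm of the cavity function of two test objects, regarded as a series in the density. The resulting recursion is closed, and the symmetry between the two objects reduces its majorant to the equation $\varphi'=\rho\,C(\beta)e^{\varphi}$. The induction over truncated series follows \cite{U,JKT}. Attraction is included through the physical clusters of Hill \cite{Hill}, which only repel each other; their weights are estimated in the spirit of \cite{PY}.

The paper is organized as follows. Section~\ref{model} contains the model and the statements. Item (\ref{i1}) is proved in Section~\ref{pf1}, item (\ref{i2}) in Sections~\ref{pf2} and \ref{pf3}, and item (\ref{i3}) in Section~\ref{pf4}. In Section~\ref{opt} we prove item (\ref{i4}) and say what remains open. Section~\ref{LST} gives error bounds for liquid state theory.

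\section{The model and the results}\label{model}

The particles have positions in a $\sigma$-finite measure space $(\X,dx)$. The main examples are $\R^d$ and a torus. Mixtures and lattice gases are included, and a non-constant density profile can be absorbed in $dx$. The pair potential $V:\X^2\to\R\cup\{\infty\}$ is measurable, symmetric and stable: for some $\bar B\ge0$ and all $\bx=(x_1,\dots,x_n)$,
\begin{equation}\label{stab}
H(\bx):=\sum_{i<j}V(x_i,x_j)\ge-\bar B(n-1).
\end{equation}
The usual condition $H\ge-Bn$ implies \eqref{stab} with $\bar B=2B$. We write $V=V_+-V_-$ for the decomposition into positive and negative parts, and set
\[
f:=e^{-\beta V}-1,\qquad a:=1-e^{-\beta V_+},\qquad p:=1-e^{-\beta V_-},\qquad b:=\beta\bar B,
\]
\[
C_+:=\sup_x\int a(x,y)\,dy,\qquad C_-:=\sup_x\int p(x,y)\,dy .
\]
We assume $0<C_++C_-<\infty$. Since $|f|\le a+e^bp$, Mayer's function is bounded and integrable. If $V\ge0$ we take $\bar B=0$ and write $C=C_+$, which is the constant $C(\beta)$ of the introduction.

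\subsection{Partition functions and graphical expansions}

For an activity measure $z$ let
\[
\Xi(z):=\sum_{k\ge0}\frac1{k!}\int e^{-\beta H(\by)}\,z^{k}(d\by).
\]
The grand-canonical correlation measures are
\begin{equation}\label{gc}
e^{-\beta H(\bx)}\,\frac{\Xi\big(e^{-\beta\sum_iV(x_i,\cdot)}z\big)}{\Xi(z)}\;z^n(d\bx).
\end{equation}

\begin{definition}
Consider graphs with $n$ labelled white and $k$ labelled black vertices. A vertex of a connected graph is an \emph{articulation} vertex if its removal leaves a component without white vertices. For $n\ge2$, $\mathcal B^{\rm AF}_{n,n+k}$ is the set of connected graphs without articulation vertices. For $n+k\geq 2$, $\mathcal B_{n,n+k}$ is the set of two-connected graphs, a single edge being two-connected.
\end{definition}

Place the white vertices at $\bx$ and the black ones at $\by$, and let $f_G$ be the product of $f$ over the edges of $G$. Define the kernels
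\[
h^{(n)}_k(\bx;\by):=\sum_{G\in\mathcal B^{\rm AF}_{n,n+k}}f_G,\quad
c_k(x_1,x_2;\by):=\sum_{G\in\mathcal B_{2,2+k}}f_G,\quad
D_k(x;\by):=-\sum_{G\in\mathcal B_{1,1+k}}f_G,
\]
with $D_0:=0$. To kernels $(F_k)_{k\geq0}$ we associate the series and the norm
\begin{equation}\label{norm}
F:=\sum_{k\ge0}\frac{\rho^k}{k!}\int F_k(\by)\,d\by,\qquad
\|F\|_\rho:=\sum_{k\ge0}\frac{\rho^k}{k!}\int|F_k(\by)|\,d\by .
\end{equation}
This defines the normalized truncated correlation functions $h^{(n)}(\bx)$, the direct correlation function $c(x_1,x_2)$ and the excess chemical potential $D(x)$. Our normalization is such that $h^{(2)}=f+O(\rho)$. We put $h^{(1)}:=1$, and we let $g^{(n)}(\bx)$ be the sum of $\prod_jh^{(|P_j|)}(\bx_{P_j})$ over the partitions $\{P_j\}$ of $\{1,\dots,n\}$.

In a homogeneous system $D=\sum_kd_k\rho^k$, and the virial series for the pressure is $\rho+\sum_k\frac k{k+1}d_k\rho^{k+1}$. We denote their common radius of convergence by $\Rv$.

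\subsection{Main results}

Let $\rho_*$ be the positive zero of the decreasing function
\begin{equation}\label{delta}
\delta(\rho):=4\exp\big(-2\rho\,e^{b}C_-\big)-3-2\rho\,C_+ .
\end{equation}
Then
\[
\rho_*\ge\frac1{2C_++8e^{\beta\bar B}C_-},\qquad\text{and}\qquad\rho_*=\frac1{2C}\quad\text{if }V\ge0 .
\]

\begin{theorem}\label{thm1}
Let $0<\rho\le\rho_*$ and $\delta=\delta(\rho)$. For all $n\ge 1$, $x\in\X$ and $\bx\in\X^n$,
\begin{equation}\label{b1}
\|D(x)\|_\rho\le\log2,\qquad\|g^{(n)}(\bx)\|_\rho\le(2e^b)^n,\qquad\sup_{\bx}\|h^{(n)}(\bx)\|_\rho<\infty,
\end{equation}
and
\begin{equation}\label{b2}
\sum_{n\ge1}\frac{(\delta\rho)^n}{n!}\int_{\X^n}\|h^{(n+1)}(x,\bx)\|_\rho\,d\bx\le1 .
\end{equation}
If $V\ge0$, so that the hypothesis reads $\rho\,C\le1/2$, then
\begin{equation}\label{b3}
\|D(x)\|_\rho\le-\log(1-\rho\,C),\qquad\|g^{(n)}(\bx)\|_\rho\le\frac{e^{-\beta H(\bx)}}{(1-\rho\,C)^{n-1}} .
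\end{equation}
If $\X$ has finite measure, the grand-canonical ensemble with activity $\rho\,e^{D(x)}dx$ has density $\rho$ and correlation functions $\rho^ng^{(n)}$.
\end{theorem}

The first bound in \eqref{b3} is an equality for a single site with a hard core.

\begin{remark}\label{compare}
On $\R^d$, Procacci \cite{P17} proved $\Rv\ge0.14476\,e^{-b}/(C_++C_-)$. Put $s=\rho\,e^b(C_++C_-)$ and $\eta=\rho\,e^bC_-\le s$. Then $\delta(\rho)\ge4e^{-2\eta}+2\eta-3-2s$, and the right hand side decreases in $\eta$ for $\eta\le1/2$. Hence Theorem~\ref{thm1} always allows $s=0.1438$, and it allows $s=0.145$ as soon as $C_+\ge C_-/50$. For a potential with a hard core the allowed value of $s$ tends to $1/2$ as $\beta\to0$. At low temperature the refinements in \cite{P20}, which reach $s\approx0.2419$ for general stable potentials, can give a larger radius for the pressure than $\rho_*$.
\end{remark}

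\begin{theorem}\label{thm2}
Let $0<\rho<\rho_*$. Then $\sup_{x_1,x_2}\|c(x_1,x_2)\|_\rho<\infty$,
\begin{equation}\label{b4}
\sup_{x_1}\,\rho\int\|c(x_1,x_2)\|_\rho\,dx_2\le\frac{\rho\,\rho_*\log2}{(\rho_*-\rho)^2},
\end{equation}
and the Ornstein-Zernike equation holds:
\begin{equation}\label{OZ}
h^{(2)}(x_1,x_2)=c(x_1,x_2)+\rho\int c(x_1,y)\,h^{(2)}(y,x_2)\,dy .
\end{equation}
\end{theorem}

Next we turn to the setting of \cite{KT}. Let $V$ be translation invariant on $\R^d$. Let $\La=(-\ell/2,\ell/2]^d$ be the torus on which two particles interact through their shortest difference vector. We assume that \eqref{stab} holds with the same $\bar B$ on $\R^d$ and on all large tori, which is automatic for $V\ge0$. A subscript $\La$ indicates the series \eqref{norm} on the torus, while $\rho_*$ refers to $\R^d$. The canonical correlation functions are
\[
\rho^{(n)}_{\La,N}(\bq):=\frac1{Z_{\La,N}(N-n)!}\int_{\La^{N-n}}e^{-\beta H(\bq,\by)}d\by,\qquad Z_{\La,N}:=\frac1{N!}\int_{\La^N}e^{-\beta H(\by)}d\by,
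\]
and $u^{(n)}_{\La,N}$ are the corresponding truncated functions.

\begin{theorem}\label{thm3}
Let $0<\rho<\rho_*$, $N=\lfloor\rho|\La|\rfloor$ and $\rho_\La=N/|\La|$. For every $n$ there is $A_n<\infty$ such that, for large $\La$,
\begin{equation}\label{b5}
\sup_{\bq\in\La^n}\big|\rho^{(n)}_{\La,N}(\bq)-\rho_\La^n\,g^{(n)}_\La(\bq)\big|\le\frac{A_n}{|\La|},
\end{equation}
where the series on the torus are evaluated at $\rho_\La$. As $\La\uparrow\R^d$ we have, pointwise, $\rho^{(n)}_{\La,N}\to\rho^ng^{(n)}$, $u^{(n)}_{\La,N}\to\rho^nh^{(n)}$ and $c_\La\to c$.
\end{theorem}

Finally, let $\varrho(z)=z+O(z^2)$ be the Mayer series of the density on $\R^d$, and let $\RM$ be its radius of convergence. As in \cite{J12}, set $\rM:=\sup_{0<z<\RM}\varrho(z)$.

\begin{theorem}\label{thm4}
Let $V\ge0$ be translation invariant on $\R^d$, with $0<C<\infty$. Then
\[
\rM<\frac1{2C}\le\Rv .
\]
In particular, for every $0<z<\RM$ the virial series converges absolutely at the density $\varrho(z)$, and its sum is that of the Mayer series of the pressure at $z$.
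\end{theorem}

\section{A closed recursion in the density, proof of Theorem~\ref{thm1}}\label{pf1}

We work with formal series $F=\sum_k\frac1{k!}\int F_k\,d\nu^k$ in a measure $\nu$, with bounded symmetric kernels. The value $F_k(y_1,\dots,y_k)$ is the coefficient of $\epsilon_1\cdots\epsilon_k$ for $\nu=\sum_j\epsilon_j\delta_{y_j}$. Thus the identities below are identities between ordinary formal power series in finitely many variables. In this section $D$, $h^{(n)}$ and $g^{(n)}$ are series in $\nu$.

We use the classical formal resummation \cite{MH,S}, see also \cite{JKT,J21}:
\begin{equation}\label{resum}
\begin{gathered}
\text{at the activity $z=e^D\nu$ the correlation measures \eqref{gc} are $g^{(n)}\nu^n$,}\\
\text{and the truncated correlation measures are $h^{(n)}\nu^n$.}
\end{gathered}
\end{equation}
Indeed, in terms of $z$ the truncated measures are sums over connected graphs with $n$ white vertices. For $n\ge2$ such a graph has a unique maximal articulation free subgraph containing the white vertices. A rooted connected graph is attached at each vertex of this subgraph, and summing over the attached graphs replaces $z$ by the density $\nu$. For $n=1$ the same summation, applied to the blocks containing the white vertex, gives $\nu=ze^{-D}$.

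To generate the truncated functions we introduce a second measure $\sigma$. Series in $(\nu,\sigma)$ are series on two copies of $\X$, and $F^\circ$ denotes $F$ at $\sigma=0$. Throughout, $\theta$ and $\theta'$ are measurable functions from $\X$ to $[0,1]$. Put
\[
\zeta:=e^D(\nu+\sigma),\qquad Z(\theta):=\Xi(\theta\zeta),
\]
where $D$ still depends on $\nu$ only, and
\begin{equation}\label{defR}
R^{(n)}_\theta(\bx):=e^{\sum_iD(x_i)}\,e^{-\beta H(\bx)}\,\frac{\Xi\big(\theta e^{-\beta\sum_iV(x_i,\cdot)}\zeta\big)}{Z(\theta)},\qquad R_\theta:=R^{(1)}_\theta .
\end{equation}
By \eqref{resum} we have $(R_1^{(n)})^\circ=g^{(n)}$, and in particular $R_1^\circ=1$. Also by \eqref{resum}, $\log Z(1)-\log Z^\circ(1)=\sum_{n\ge1}\frac1{n!}\int h^{(n)}d\sigma^n$. Differentiating in $\sigma$ gives
\begin{equation}\label{genh}
R_1(x)=1+\sum_{n\ge1}\frac1{n!}\int h^{(n+1)}(x,\bx)\,\sigma^n(d\bx).
\end{equation}

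The repulsion of a particle at $x$ is switched on by means of
\[
\theta_{x,t}:=1-t\,a(x,\cdot)\quad(0\le t\le1),\qquad\theta_x:=\theta_{x,1},\qquad\theta_{\bx}:=\prod_i\theta_{x_i}.
\]
The central object is
\begin{equation}\label{defPhi}
\Phi(\theta,\theta'):=\log\frac{Z(\theta\theta')}{Z(\theta)}-\log\frac{Z^\circ(\theta')}{Z^\circ(1)} .
\end{equation}
It has no constant term, and $\Phi^\circ$ is \emph{symmetric} in its two arguments. By \eqref{defR},
\begin{equation}\label{deriv}
\frac d{dt}\log Z(\theta\theta_{x,t})=-\int a(x,y)\,\theta(y)\,R_{\theta\theta_{x,t}}(y)\,(\nu+\sigma)(dy).
\end{equation}
Therefore
\begin{equation}\label{rec}
\Phi(\theta,\theta_{x,s})=\int_0^s\!dt\int a(x,y)\Big[R^\circ_{\theta_{x,t}}(y)\,\nu(dy)-\theta(y)R_{\theta\theta_{x,t}}(y)\,(\nu+\sigma)(dy)\Big].
\end{equation}
For $V\ge0$ one has $R_\theta(y)=e^{\Phi(\theta,\theta_y)}$, so that \eqref{rec} is already closed. In general we need the weights
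\[
w(\bx;\by):=e^{-\beta H_+(\bx,\by)}\sum_G\ \prod_{\{i,j\}\in E(G)}\big(e^{\beta V_-}-1\big)_{ij}\ \ge0 .
\]
Here $H_+$ is the energy associated with $V_+$. The sum is over the graphs with white vertices at $\bx$ and black vertices at $\by$ in which every black vertex is connected to some white one. Note that $w(x;\varnothing)=1$.

Fix $\rho\le\rho_*$ and define
\[
r:=\rho\,C_+,\quad\eta:=\rho\,e^bC_-,\quad\tau:=e^{2\eta},\quad L:=\frac\tau{2-\tau},\quad K:=\frac1{1-rL}.
\]
The condition $\delta\ge0$ gives $1\le\tau\le4/3$. Since $1+\delta=2/L-2r$, it also gives $rL\le1/2$, and we have
\begin{equation}\label{param}
(1+\delta)LK=2,\qquad\frac{(1+\delta)K}{2-\tau}=\frac2\tau .
\end{equation}

\begin{lemma}\label{clusters}
For every $\bx\in\X^n$ and every activity $z$, as formal series,
\begin{equation}\label{hill}
e^{-\beta H(\bx)}\,\Xi\big(e^{-\beta\sum_iV(x_i,\cdot)}z\big)=\sum_{k\ge0}\frac1{k!}\int w(\bx;\by)\,\Xi(\theta_{\bx}\theta_{\by}z)\,z^k(d\by).
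\end{equation}
Furthermore,
\begin{equation}\label{forest}
\sum_{k\ge0}\frac{(2\rho/\tau)^k}{k!}\int w(\bx;\by)\,d\by\le e^{b(n-1)}\tau^n .
\end{equation}
\end{lemma}

The proof is given at the end of the section. Let $M(x):=e^{D(x)}Z^\circ(\theta_x)/Z^\circ(1)$. By \eqref{defPhi}, $e^{D(x)}Z(\theta\theta_x)/Z(\theta)=M(x)e^{\Phi(\theta,\theta_x)}$. Telescoping, we find
\begin{equation}\label{Pi}
\Pi_\theta(\bx):=e^{\sum_iD(x_i)}\frac{Z(\theta\theta_{\bx})}{Z(\theta)}=\prod_{j=1}^nM(x_j)\exp\Phi\big(\theta\theta_{x_1}\cdots\theta_{x_{j-1}},\theta_{x_j}\big).
\end{equation}
Then \eqref{hill}, at the activity $\theta\zeta$, gives
\begin{equation}\label{Rn}
R^{(n)}_\theta(\bx)=\sum_{k\ge0}\frac1{k!}\int w(\bx;\by)\,\Pi_\theta(\bx,\by)\prod_{j=1}^k\theta(y_j)(\nu+\sigma)(dy_j).
\end{equation}
For $n=1$ this reads $R_\theta(x)=M(x)e^{\Phi(\theta,\theta_x)}(1+S_\theta(x))$, with
\begin{equation}\label{S}
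S_\theta(x):=\sum_{k\ge1}\frac1{k!}\int w(x;\by)\,\Pi_{\theta\theta_x}(\by)\prod_{j=1}^k\theta(y_j)(\nu+\sigma)(dy_j).
\end{equation}
Take $\theta=1$ and $\sigma=0$. Since $R_1^\circ=1$ and $\Phi^\circ(1,\cdot)=0$, we obtain
\begin{equation}\label{RM}
M(x)=\frac1{1+S^\circ_1(x)},\qquad\text{hence}\qquad R_\theta(x)=e^{\Phi(\theta,\theta_x)}\,\frac{1+S_\theta(x)}{1+S^\circ_1(x)} .
\end{equation}
Equations \eqref{rec}, \eqref{Pi}, \eqref{S} and \eqref{RM} form a closed system in which the activity does not appear.

For a series in $(\nu,\sigma)$, let $\|F\|$ be obtained by replacing the kernels by their moduli, $\nu$ by $\rho\,dx$, and $\sigma$ by $\delta\rho\,dx$. This seminorm is submultiplicative, and $\|F^\circ\|=\|F^\circ\|_\rho\le\|F\|$.

\begin{lemma}\label{main}
Let $\varphi(s):=-\log(1-rLs)$. For all $\theta$, $x\in\X$ and $s\in[0,1]$,
\begin{equation}\label{mainbound}
\|\Phi(\theta,\theta_{x,s})\|\le\varphi(s),\qquad\|S_\theta(x)\|\le\tau-1 .
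\end{equation}
Moreover,
\begin{equation}\label{aux}
\|\Pi_\theta(y_1,\dots,y_k)\|\le\Big(\frac K{2-\tau}\Big)^k,\qquad\|R_\theta(y)\|\le LK,\qquad\|R^\circ_{\theta_{x,t}}(y)\|\le Le^{\varphi(t)} .
\end{equation}
\end{lemma}

We postpone also this proof, and first conclude the argument.

\medskip
{\it Proof of Theorem~\ref{thm1}:}
By the definition of $M$ and by \eqref{deriv},
\[
D(x)=-\log\big(1+S_1^\circ(x)\big)+\int_0^1dt\int a(x,y)R^\circ_{\theta_{x,t}}(y)\,\nu(dy).
\]
Since $\varphi'=rLe^\varphi$ and $e^{\varphi(1)}=K$, Lemma~\ref{main} and \eqref{param} give
\[
\|D(x)\|_\rho\le-\log(2-\tau)+\log K\le\log2 .
\]
From \eqref{Rn}, \eqref{aux}, \eqref{param} and \eqref{forest} we obtain
\begin{equation}\label{Rnbound}
\|R^{(n)}_1(\bx)\|\le\Big(\frac K{2-\tau}\Big)^ne^{b(n-1)}\tau^n=e^{b(n-1)}(LK)^n\le2^ne^{b(n-1)} .
\end{equation}
This bounds $g^{(n)}$. It also bounds $h^{(n)}$, which is a polynomial in the $g^{(j)}$, $j\le n$, by M\"obius inversion over partitions. Inequality \eqref{b2} follows from \eqref{genh} and $\|R_1(x)\|\le2$.

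If $V\ge0$, then $\tau=L=1$, $M=1$ and $K=1/(1-\rho\,C)$, which gives the first bound in \eqref{b3}. In this case $g^{(n)}=e^{-\beta H}\Pi_1^\circ$, and the factor $j=1$ in \eqref{Pi} equals $1$. This gives the second bound.

Finally, suppose that $\X$ has finite measure, and let $\psi\in\mathbb C$ with $|\psi|\le\delta$. Multiply \eqref{defR}, for $\theta=1$, by $Z(1)$, and insert $\nu=\lambda\rho\,dx$ and $\sigma=\psi\nu$. By the bounds above and by stability, both sides are holomorphic for $|\lambda|<1$ and continuous for $|\lambda|\le1$. They have the same Taylor coefficients, so they agree at $\lambda=1$. With $z=\rho\,e^Ddx$ this says that
\begin{equation}\label{true}
e^{\sum_iD(x_i)}e^{-\beta H(\bx)}\,\Xi\big(e^{-\beta\sum_iV(x_i,\cdot)}(1+\psi)z\big)=R^{(n)}_1(\bx)\,\Xi\big((1+\psi)z\big).
\end{equation}
For $\psi=0$ we have $\Xi(z)>0$, and the last assertion follows from \eqref{gc}.
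\qed

\medskip
It remains to prove the two lemmas.

\medskip
{\it Proof of Lemma~\ref{clusters}.}
The left hand side of \eqref{hill} equals $\sum_k\frac1{k!}\int e^{-\beta H(\bx,\by)}z^k(d\by)$. Write $e^{-\beta H}=e^{-\beta H_+}\sum_G\prod_{E(G)}(e^{\beta V_-}-1)$, where $G$ runs over all graphs. Separate the black vertices that are connected to a white one from the rest. The two groups interact only through $V_+$, and the sum over the graphs on the second group restores its full Boltzmann factor. This is \eqref{hill}.

Next, $e^{\beta V_-}-1=e^{\beta V_-}p$ and $1=e^{\beta V_-}(1-p)$. Hence $w(\bx;\by)$ equals $e^{-\beta H(\bx,\by)}$ times the probability that every black vertex is connected to a white one, when the edges are open independently with probabilities $p$. This event requires an open spanning forest with exactly one white vertex in each tree. There are $n(n+k)^{k-1}$ such forests. Using \eqref{stab} and integrating from the leaves, we get
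\[
\int w(\bx;\by)\,d\by\le e^{b(n+k-1)}\,n(n+k)^{k-1}C_-^k .
\]
Now use $\sum_{k\geq0}n(n+k)^{k-1}(te^{-t})^k/k!=e^{nt}$, valid for $0\le t\le1$. With $t=2\eta$ we have $te^{-t}=2\eta/\tau$, and \eqref{forest} follows.
\qed

\medskip
{\it Proof of Lemma~\ref{main}.}
Let $\|\cdot\|_m$ be the part of $\|\cdot\|$ of total degree at most $m$. It is again submultiplicative, and $\|F-1\|_m=\|F\|_m-1$ if $F$ has constant term $1$. We prove \eqref{mainbound} for $\|\cdot\|_m$ by induction on $m$, simultaneously for all $\theta$, $x$ and $s$. For $m=0$ both left hand sides vanish.

Assume \eqref{mainbound} for $\|\cdot\|_m$. By \eqref{RM}, $\|M(y)\|_m\le1/(2-\tau)$. Also $\|e^{\Phi(\theta,\theta_y)}\|_m\le e^{\varphi(1)}=K$. With \eqref{Pi} and \eqref{RM} this gives the first two bounds in \eqref{aux} for $\|\cdot\|_m$. For the third one we use the symmetry:
\[
\|\Phi^\circ(\theta_{x,t},\theta_y)\|_m=\|\Phi^\circ(\theta_y,\theta_{x,t})\|_m\le\varphi(t).
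\]

Every term of \eqref{S} contains at least one integration, which raises the degree. Hence, by \eqref{param} and by \eqref{forest} without its term $k=0$,
\[
\|S_\theta(x)\|_{m+1}\le\sum_{k\ge1}\frac1{k!}\Big(\frac{(1+\delta)\rho K}{2-\tau}\Big)^k\int w(x;\by)\,d\by\le\tau-1 .
\]

In \eqref{rec} the coefficient of $\nu(dy)$ in the square bracket is
\[
\big(1-\theta(y)\big)+\big(R^\circ_{\theta_{x,t}}(y)-1\big)-\theta(y)\big(R_{\theta\theta_{x,t}}(y)-1\big),
\]
and the coefficient of $\sigma(dy)$ is $-\theta(y)R_{\theta\theta_{x,t}}(y)$. The seminorm $\|\cdot\|_m$ of the first, plus $\delta$ times that of the second, is at most
\[
1-\theta(y)+Le^{\varphi(t)}-1+\theta(y)(LK-1)+\delta\,\theta(y)LK
=Le^{\varphi(t)}+\theta(y)\big[(1+\delta)LK-2\big].
\]
The last bracket vanishes by \eqref{param}. Therefore
\[
\|\Phi(\theta,\theta_{x,s})\|_{m+1}\le\int_0^srLe^{\varphi(t)}\,dt=\varphi(s).
\]
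This closes the induction. Letting $m\to\infty$ gives \eqref{mainbound} and \eqref{aux}.
\qed

\section{Direct correlation function, proof of Theorem~\ref{thm2}}\label{pf2}

{\it Proof of Theorem~\ref{thm2}:}
The definitions give $c_k(x_1,x_2;\by)=-D_{k+1}(x_1;x_2,\by)$. Applying \eqref{b1} at $\rho_*$, we find
\[
\rho\int\|c(x_1,x_2)\|_\rho\,dx_2=\sum_{j\ge1}j\,\frac{\rho^j}{j!}\int|D_j(x_1;\by)|\,d\by\le\log2\,\sum_{j\ge1}j\Big(\frac\rho{\rho_*}\Big)^j,
\]
which is \eqref{b4}.

A graph in $\mathcal B^{\rm AF}_{2,2+k}$ is a chain of blocks leading from $x_1$ to $x_2$. If it is not two-connected, we cut it at the first cutpoint, as in \cite{S,KT}. We obtain a two-connected graph followed by an articulation free one, and this decomposition is a bijection. Thus \eqref{OZ} holds for the kernels. By \eqref{b1} and \eqref{b4}, its last term has norm $\|\cdot\|_\rho$ bounded uniformly in $x_1,x_2$, and so has its left hand side. The same is then true for $c(x_1,x_2)$, and \eqref{OZ} holds for the sums of the series.
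\qed

\section{Canonical ensemble, proof of Theorem~\ref{thm3}}\label{pf3}

We use a local limit theorem for the number of particles, a standard route to the equivalence of ensembles \cite{DT}. All constants below are independent of $\La$ and $\bq$.

The constants $C_\pm$ of the torus do not exceed those of $\R^d$, and $\rho_\La\le\rho$. Hence \eqref{Rnbound} and \eqref{true} apply on $\La$ at the density $\rho_\La$, for all $|\psi|\le\delta(\rho)$, where $0<\delta(\rho)\le1$. By translation invariance the activity $z=\rho_\La e^{D_\La}$ is a constant, and $\rho_\La/2\le z\le2\rho_\La$. For $\xi\in\mathbb C$ put
\[
Y_n(\bq;\xi):=\sum_{k\ge0}\frac{\xi^{n+k}}{k!}\int_{\La^k}e^{-\beta H(\bq,\by)}d\by,\qquad Y_0=\Xi .
\]
The coefficient of $\xi^N$ in $Y_n$ is $Z_{\La,N}\,\rho^{(n)}_{\La,N}(\bq)$.

For $n=1$, \eqref{true} says that $\frac d{d\psi}\Xi((1+\psi)z)=\Xi((1+\psi)z)\,\rho_\La\int_\La R_1(x)\,dx$, where $|R_1|\le2$. It follows that $\Psi(t):=\log[\Xi(e^tz)/\Xi(z)]$ is holomorphic for $|t|<\log(1+\delta(\rho))$, with $|\Psi'|\le4N$ and $\Psi'(0)=N$. Thus, on a smaller disc,
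\begin{equation}\label{Psi}
\Psi(t)=Nt+\tfrac12v\,t^2+O(|\La||t|^3),\qquad0\le v=O(|\La|).
\end{equation}
By \eqref{true} and \eqref{Rnbound}, the function $\Gamma(t):=Y_n(\bq;e^tz)/\Xi(e^tz)$ is holomorphic on the original disc and bounded there by a constant $\Gamma_n$, with $\Gamma_0=1$. Moreover $\Gamma(0)=\rho_\La^ng^{(n)}_\La(\bq)$.

\begin{lemma}\label{char}
There is $\gamma>0$ such that, for large $\La$, all $n\ge0$ and $|\alpha|\le\pi$,
\[
|Y_n(\bq;e^{i\alpha}z)|\le\Gamma_n\,\Xi(z)\,e^{-\gamma|\La|\alpha^2}.
\]
\end{lemma}

{\it Proof of Theorem~\ref{thm3}:}
Cauchy's formula gives
\[
\rho^{(n)}_{\La,N}(\bq)-\Gamma(0)=\frac{\int_{-\pi}^\pi\big[Y_n(\bq;e^{i\alpha}z)-\Gamma(0)\,\Xi(e^{i\alpha}z)\big]e^{-iN\alpha}\,d\alpha}{\int_{-\pi}^\pi\Xi(e^{i\alpha}z)\,e^{-iN\alpha}\,d\alpha}.
\]
Divide both integrals by $\Xi(z)$. By Lemma~\ref{char}, the region $|\alpha|>|\La|^{-2/5}$ contributes $O(\exp(-\gamma|\La|^{1/5}))$ to each of them. The case $n=0$ of the lemma also shows that $v\ge2\gamma|\La|$.

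On the remaining interval, by \eqref{Psi}, the integrand of the denominator is
\[
e^{-v\alpha^2/2}\big(1+O(|\La||\alpha|^3)\big),
\]
so the denominator is of exact order $|\La|^{-1/2}$. The integrand of the numerator has the additional factor $i\alpha\Gamma'(0)+O(\alpha^2)$. The odd term $\alpha e^{-v\alpha^2/2}$ integrates to zero, so the numerator is $O(|\La|^{-3/2})$. This proves \eqref{b5}.

To take the limit, fix $\rho<\rho_1<\rho_*$. Theorems~\ref{thm1} and \ref{thm2}, at the density $\rho_1$, bound the $k$-th terms of $h^{(n)}_\La$ and $c_\La$ by a constant times $(\rho/\rho_1)^k$. It therefore suffices to treat one graph at a time. Choose in it a spanning forest rooted at the white vertices, and integrate over the displacements along the edges of the forest. For fixed displacements and large $\La$, the integrand coincides with the one on $\R^d$. Since $f$ is bounded and integrable, dominated convergence applies. Hence $h^{(n)}_\La\to h^{(n)}$ and $c_\La\to c$. The other limits follow from \eqref{b5} and from the partition formulas relating truncated and full correlation functions.
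\qed

\medskip
{\it Proof of Lemma~\ref{char}.}
Expand the attractive part of $e^{-\beta H}$ in graphs, as in the proof of Lemma~\ref{clusters}. Write the weight $\xi$ of each isolated black vertex as $\epsilon\xi+(1-\epsilon)\xi$, and sum first over the vertices that receive $\epsilon\xi$. These interact only through $V_+$, so that
\[
Y_n(\bq;\xi)=\int\xi^{|\omega|}\,\Xi_+(\epsilon\xi\,\theta_\omega)\,Q(d\omega).
\]
Here $\omega$ is the configuration of all other vertices, the white ones included, $Q$ is a positive measure independent of $\xi$, and $\Xi_+$ is the partition function of $V_+$.

By the tree-graph inequality \cite{Pen}, for $\epsilon|\xi|C_+<1/e$ we have $\log\Xi_+(\epsilon\xi\theta)=\sum_{j\geq1}(\epsilon\xi)^jb_j$. The coefficients are real, with $b_1=\int_\La\theta$ and $|b_j|\le j^{j-2}C_+^{j-1}b_1/j!$. Choose $\epsilon$ so small that $\sum_{j\ge2}j^j(2\epsilon\rho\,C_+)^{j-1}/j!\le1/2$. Since $1-\cos j\alpha\le j^2(1-\cos\alpha)$, we obtain
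\[
|\Xi_+(\epsilon e^{i\alpha}z\theta)|\le\Xi_+(\epsilon z\theta)\,\exp\Big(-\kappa\int_\La\theta\Big),\qquad\kappa:=\tfrac12\epsilon z(1-\cos\alpha).
\]
Now $\int_\La\theta_\omega\ge|\La|-C_+|\omega|$, and $\Xi_+$ is increasing on positive activities. Therefore, for small $\epsilon$,
\[
|Y_n(\bq;e^{i\alpha}z)|\le e^{-\kappa|\La|}\,Y_n(\bq;e^{\kappa C_+}z)\le\Gamma_n\,\Xi(z)\,e^{-\kappa|\La|+\Psi(\kappa C_+)}.
\]
Since $NC_+\le|\La|/2$, \eqref{Psi} gives $\Psi(\kappa C_+)\le\frac34\kappa|\La|$ after decreasing $\epsilon$ once more. Finally, $\kappa\ge\epsilon z\alpha^2/\pi^2$ and $z\ge\rho/4$ for large $\La$.
\qed

\section{Comparison with the activity expansion, proof of Theorem~\ref{thm4}}\label{pf4}

In this section $V\ge0$ and $a(x,y)=a(x-y)$ on $\R^d$. We compare the densities at the activities $z$ and $-z$ by a second order expansion, of the type underlying the alternating bounds of Lieb \cite{Lieb}. Set
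\[
\chi(y):=\int a(y')\big(1-a(y-y')\big)dy',\qquad W:=\int a(y)\chi(y)\,dy .
\]

\begin{lemma}\label{pm}
For $0<z<\RM$,
\begin{equation}\label{pmineq}
\frac1{\varrho(z)}\ge2C+\frac1{|\varrho(-z)|}+\frac{z^2W^2}{6C}.
\end{equation}
\end{lemma}

{\it Proof of Theorem~\ref{thm4}:}
The Fourier transform $\hat a$ is real, and $|\hat a(k)|<C$ for $k\ne0$. Hence
\[
C^2-W=(2\pi)^{-d}\int\hat a^3<C\,(2\pi)^{-d}\int\hat a^2=C\int a^2\le C^2,
\]
so $W>0$. The second term on the right of \eqref{pmineq} is bounded away from zero for small $z$, and the third one is bounded away from zero for all other $z$. Thus $\rM<1/(2C)$, while $\Rv\ge1/(2C)$ by Theorem~\ref{thm1}. The virial series at $\varrho(z)$ and the Mayer series of the pressure are then real analytic in $z\in[0,\RM)$. They agree near $0$, hence on the whole interval.
\qed

\medskip
{\it Proof of Lemma~\ref{pm}.}
Let $\phi_n(\bx)$ be the sum of $f_G$ over the connected graphs on $n$ vertices, so that
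\[
\varrho(z)=\sum_{n\geq1}\frac{z^n}{(n-1)!}\int\phi_n(0,x_2,\dots,x_n)\,dx_2\cdots dx_n .
\]
We use Groeneveld's sign rule for non-negative potentials, $(-1)^{n-1}\phi_n\ge0$ (\cite{G62}, \cite[Section 4.5]{R}). It implies that the series converges for $|z|<\RM$ also with $|\phi_n|$ in place of $\phi_n$.

Let $z$ be real with $|z|<\RM$, and let $1-\theta$ be integrable. Since $1-\prod_i\theta(x_i)\le\sum_i(1-\theta(x_i))$, the series in
\[
E_z(\theta):=\exp\Big(\sum_{n\ge1}\frac{z^n}{n!}\int\Big(\prod_i\theta(x_i)-1\Big)\phi_n(\bx)\,d\bx\Big)
\]
is absolutely convergent. If $\Xi_\La$ is the partition function of a box with free boundary conditions, then $\Xi_\La(\theta z)/\Xi_\La(z)\to E_z(\theta)$ as $\La\uparrow\R^d$. These ratios are bounded in terms of $z$ and $\int(1-\theta)$. In particular $\varrho(z)=zE_z(\theta_y)$ for every $y$, so $\varrho(z)$ has the sign of $z$.

For $z>0$, $E_z$ is increasing in $\theta$, because $\Xi_\La$ is. On the other hand, by the sign rule every term of $\log E_{-z}$ is decreasing in $\theta$. Keeping only the term $n=1$, we get
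\begin{equation}\label{mono}
\frac{E_z(\theta\theta')}{E_z(\theta')}\le1,\qquad\frac{E_{-z}(\theta\theta')}{E_{-z}(\theta')}\ge1+z\int\theta'(1-\theta)\qquad(z>0).
\end{equation}

Apply Taylor's formula to $t\mapsto\Xi_\La(\theta_{0,t}z)$, divide by $\Xi_\La(z)$ and let $\La\uparrow\R^d$. For either sign of $z$ this gives
\[
\frac{\varrho(z)}z=E_z(\theta_0)=1-C\varrho(z)+z\varrho(z)J(z),
\]
where
\[
J(z):=\int_0^1(1-t)\,dt\iint a(y)a(y')\big(1-a(y-y')\big)\frac{E_z(\theta_{0,t}\theta_{y'}\theta_y)}{E_z(\theta_y)}\,dy\,dy' .
\]
Equivalently, $1/z=1/\varrho(z)-C+zJ(z)$. Adding the identities for $z>0$ and for $-z$, we obtain
\[
\frac1{\varrho(z)}=2C+\frac1{|\varrho(-z)|}+z\big(J(-z)-J(z)\big).
\]
We apply \eqref{mono} with $\theta=\theta_{0,t}\theta_{y'}$ and $\theta'=\theta_y$. Since $\int\theta_y(1-\theta_{0,t}\theta_{y'})\ge t\chi(y)$, it follows that
\[
J(-z)-J(z)\ge z\int_0^1t(1-t)\,dt\int a\chi^2\ge\frac{zW^2}{6C},
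\]
where the last step is the Cauchy-Schwarz inequality.
\qed

\section{Towards the optimal constants}\label{opt}

Two homogeneous models on $\X=\{1,2\}$, with the counting measure, limit the possible improvements of Theorem~\ref{thm1}.

\begin{proposition}\label{examples}
\begin{enumerate}
\item[(a)] If $V(1,2)=\infty$ and $V(1,1)=V(2,2)=0$, then $C=1$ and $\Rv<0.63<\log2=\RM$.
\item[(b)] If $V(1,2)=-1$ and $V(1,1)=V(2,2)=\infty$, then $\bar B=C_+=1$ and $\Rv<1/(4e^bC_-)$.
\end{enumerate}
\end{proposition}

{\it Proof.}
(a) Here $\Xi=e^{z_1}+e^{z_2}-1$. For equal activities the density is $z/(2-e^{-z})$, whence $\RM=\log2$. The inverse function is
\[
z(\rho)=2\rho-T(\rho e^{-2\rho}),
\]
where $T$ is the solution of $T(s)=se^{T(s)}$ with $T(0)=0$. The function $T$ is holomorphic off $[1/e,\infty)$, and $T'(s)\to\infty$ as $s\uparrow1/e$.

Let $\rho$ move from $0$ to $1/2$ along the real axis, and then along the curve $\rho=\frac y2(\cot y+i)$, $0<y<\pi$. On this curve
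\[
|\rho|=\frac y{2\sin y},\qquad\rho e^{-2\rho}=\frac y{2\sin y}\,e^{-y\cot y},
\]
and both expressions increase with $y$. At $y=1.14$ the first is below $0.628$ and the second exceeds $0.371>1/e$. Hence, along this path, $\rho e^{-2\rho}$ increases from $0$ to $1/e$ within the disc $|\rho|<0.628$. Its derivative does not vanish at the endpoint, so $z'(\rho)$ is unbounded along the path. As $z(\rho)=\rho e^{D}$ is holomorphic for $|\rho|<\Rv$, we conclude that $\Rv\le0.628$.

(b) Now $\Xi=1+z_1+z_2+e^\beta z_1z_2$ and $e^bC_-=e^\beta-1$. The activity solves
\[
e^\beta(1-\rho)z^2+(1-2\rho)z-\rho=0 .
\]
The discriminant $1+4(e^\beta-1)\rho(1-\rho)$ is the square of a holomorphic function for $|\rho|<\Rv$. But it has a simple zero between $-1/(4(e^\beta-1))$ and $0$.
\qed

\medskip
Suppose that $\rho\,(A_+C_++A_-e^{\beta\bar B}C_-)\le1$ implies convergence on every state space. Then $A_+>1.58$ by (a), and $A_-\ge4$ by (b) with $\beta\to\infty$. Theorem~\ref{thm1} gives $A_+=2$ and $A_-=8$.

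We have not determined the optimal values. For non-negative potentials on general state spaces, the best constant in the condition on $\rho\,C$ lies between $0.5$ and $0.63$. Example (a) also shows that the conjecture fails on general state spaces if it is read as the inequality $\Rv\ge\RM$ between a density and an activity. For translation invariant potentials on $\R^d$, Theorem~\ref{thm1} gives this inequality whenever $\RM\le1/(2C)$, and we leave the other case open. Finally, Theorem~\ref{thm3} concerns the canonical correlation functions themselves. We do not claim that the polymer expansion at fixed $N$ used in \cite{KT} converges in the larger domain.

\section{Applications to liquid state theory}\label{LST}

Theorem~\ref{thm1} gives explicit truncation errors. If $\rho\le\rho_*$ and the terms of order larger than $k$ are dropped, the error is at most $(\rho/\rho_*)^{k+1}\log2$ for the excess chemical potential, and at most $(\rho/\rho_*)^{k+1}(2e^b)^n$ for $g^{(n)}$. For hard spheres in dimension $d$ these bounds hold up to the packing fraction $2^{-d-1}$. For hard discs this is $0.125$, compared with $0.075$ in \cite{NF,J21}.

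The Percus-Yevick closure consists in neglecting the function
\[
m:=c-f\,(1+h^{(2)}-c),
\]
whose terms of order $0$ and $1$ in $\rho$ vanish. For $\rho\le\rho_1<\rho_*$, Theorems~\ref{thm1} and \ref{thm2} give
\[
\sup|m|\le(\rho/\rho_1)^2\,\sup\|m\|_{\rho_1}<\infty .
\]
Thus the second order error estimate of \cite{KT} for this closure holds in the whole range $\rho<\rho_*$.

\end{document}
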